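\documentclass{scrartcl}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{corA}[thmA]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Isom}{\mathrm{Isom}}
\newcommand{\Sep}{\mathrm{Sep}}
\newcommand{\Conf}{\mathrm{Conf}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\B}{\mathcal B}
\newcommand{\F}{\mathcal F}
\newcommand{\M}{\mathcal M}
\newcommand{\hq}{/\!\!/}

\title{Moduli Spaces of Reducible 3-Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the rational cohomology of $B\Diff^+(M)$ in all but finitely many degrees, for every closed oriented 3-manifold $M$ that is not prime. We present $M$ as irreducible pieces joined by thin handles, which expresses the moduli space through framed configuration spaces. We then localize to configurations lying on circles.

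The cohomology is finite dimensional unless $M$ is a connected sum of lens spaces and copies of $S^1\times S^2$. In that case it is eventually periodic, and is given by the twisted cohomology of moduli spaces of curves. For $\#^g S^1\times S^2$ our formula holds in all degrees $k\geq 9g-9$.
\end{abstract}

\tableofcontents

\addsec{Introduction}

This paper is about the moduli spaces $B\Diff^+(M)$ of closed, connected, oriented 3-manifolds. Their cohomology is the ring of characteristic classes of smooth $M$-bundles. For prime $M$ the homotopy type of the diffeomorphism group is known. The first example is Hatcher's theorem $\Diff^+(S^3)\simeq\SO(4)$, by which $H^*(B\Diff^+(S^3))$ is a polynomial ring on two classes of degree $4$.

Connected sums are harder. Their study goes back to C\'esar de S\'a--Rourke, Hendriks--Laudenbach, Hendriks--McCullough and Hatcher; see \cite{BBS26} for the history. Recently Boyd, Bregman and Steinebrunner proved Kontsevich's conjecture that $B\Diff_\partial(M)$ is a finite complex when $\partial M\neq\emptyset$ \cite{BBS24}. For closed $M$ they proved that the moduli space has finite type. This leaves two problems for a closed manifold: to decide whether the rational cohomology is finite dimensional, and to compute it when it is not. The computations known to us concern two summands. They are the case $(S^1\times S^2)^{\#2}$, treated in \cite{BBS26}, and the sum of two generic lens spaces, treated by Lelkes \cite{Lel}.

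We solve the first problem for all non-prime manifolds, and the second outside an explicit finite range of degrees. Put $U_g=\#^gS^1\times S^2$. Throughout the paper
\[
M=P_1\#\cdots\#P_n\#U_g,\qquad g+n\geq2,
\]
where the $P_i$ are irreducible and different from $S^3$.

The answer is stated in terms of surfaces. A \emph{labelled surface} is a compact connected oriented surface $F$ with nonempty boundary and finitely many interior cone points. Each cone point has a label $(\alpha,\beta)$ with $\alpha\geq2$ and $\beta\in(\Z/\alpha)^\times$. Such a surface is the orbit space of a circle $T_F$ acting on a closed oriented 3-manifold $M(F)$, and
\[
M(F)\cong L(\alpha_1,\beta_1)\#\cdots\#L(\alpha_n,\beta_n)\#U_{b_1(F)} .
\]
If there are no cone points, then $M(F)=\partial(F\times D^2)$.

Let $\F(M)$ be the finite set of isomorphism classes of labelled surfaces with $M(F)\cong M$ as oriented manifolds. For $F\in\F(M)$ let $N(T_F)$ be the normalizer of $T_F$ in $\Diff^+(M)$. Let $\Gamma_F$ be the group of isotopy classes of label-preserving diffeomorphisms of $F$. These may permute the boundary circles and may reverse the orientation. We write $\varepsilon$ for the orientation character of $\Gamma_F$, and $H_1(F)$ for the rational homology of the underlying surface.

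\begin{thmA}\label{thm:main}
\begin{enumerate}
\item If some $P_i$ is not a lens space, then $H^*(B\Diff^+(M);\Q)$ is finite dimensional.
\item Suppose that all $P_i$ are lens spaces. Put $D=9g+7n-9$ if $n\geq1$, and $D=9g-10$ if $n=0$. For $k>D$ the restriction map
\[
H^k(B\Diff^+(M);\Q)\longrightarrow\bigoplus_{F\in\F(M)}H^k(BN(T_F);\Q)
\]
is an isomorphism. Moreover, for all $k$,
\[
H^k(BN(T_F);\Q)\cong\bigoplus_{i+j+2m=k}H^i\bigl(\Gamma_F;\ \Lambda^jH_1(F)\otimes\varepsilon^{j+m}\bigr),
\]
where $i,j,m\geq0$.
\end{enumerate}
\end{thmA}

For $M=U_g$ the sum is over the surfaces of genus $h$ with $b\geq1$ boundary circles such that $2h+b-1=g$. The moduli spaces $\M_h$ of curves of all genera up to $g/2$ therefore appear in the cohomology of a single moduli space of 3-manifolds.

\begin{corA}\label{cor:main}
Let $R=H^*(B\Diff^+(M);\Q)$, and let $b_k=\dim R^k$.
\begin{enumerate}
\item $R$ is finite dimensional if and only if $M$ has no effective circle action.
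\item Otherwise $R$ is a finitely generated algebra of Krull dimension one, and $b_k=b_{k+4}$ for large $k$. The minimal primes of $R$ correspond to the conjugacy classes of circles in $\Diff^+(M)$.
\item For $M=U_g$ and $k\geq9g-9$,
\[
b_k+b_{k+1}+b_{k+2}+b_{k+3}\ \geq\ \sum_{2\leq h\leq g/2}\dim H^*(\M_h;\Q).
\]
In particular this sum grows faster than exponentially in $g$.
\end{enumerate}
\end{corA}

We do not determine the cohomology in the remaining low degrees.

Our strategy comes from the work of Campos, Idrissi and Willwacher on configuration spaces of surfaces \cite{CIW}. They replace a closed surface by a sphere with thin handles attached at marked points, glue by means of the cyclic structure on the framed little 2-disks operad, and reduce the computation to points moving along intervals. We make the same replacement one dimension higher, and for the moduli space itself.

The decomposition of the moduli space that we use is that of \cite{BBS24,BBS26}. Giansiracusa had used a similar one for handlebodies \cite{Gia}. The formality theorem used in \cite{CIW} is not available, since the framed little 3-disks operad is not formal \cite{KW}. Its role is taken by localization in equivariant cohomology, which Khoroshkin and Willwacher applied to the little disks operads in \cite{KW}. Theorem \ref{thm:main} is an analogue for $\Diff^+(M)$ of the theorems of Borel and Quillen on compact transformation groups \cite{Qui}.

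\subsection*{Idea of proof}
There are three steps.
\begin{itemize}
\item The space $B\Diff^+(M)$ is glued from moduli spaces of manifolds with a system of spheres. When the $P_i$ are lens spaces, making the handles thin identifies each of these with the homotopy quotient of a finite dimensional manifold by a compact group. This is done in Section \ref{sec:thin}.
\item The spaces $BN(T_F)$ are glued in the same way from invariant sphere systems, which are systems of arcs on $F$. We prove this, and compute the cohomology of $BN(T_F)$, in Section \ref{sec:surfaces}.
\item In the thin model, the invariant systems give the configurations with infinite stabilizer. The other configurations have no rational cohomology above the dimension of their orbit space. We assemble these bounds in Section \ref{sec:proof}.
\end{itemize}

\section{Notation and recollections}

\subsection{Generalities}
Cohomology has coefficients in $\Q$ unless others are shown. Manifolds and actions are smooth, and diffeomorphism groups carry the $C^\infty$ topology. We write $Y\hq K$ for the homotopy quotient. For a map $A\to Y$ we write $H^*(Y,A)$ for the reduced cohomology of its mapping cone.

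The \emph{moduli space} of a class of objects is the disjoint union, over isomorphism classes, of the classifying spaces of their automorphism groups. A \emph{circle} in $\Diff^+(M)$ is the image of an effective action of $S^1$.

With $\zeta=e^{2\pi i/\alpha}$, the lens space $L(\alpha,\beta)$ is the quotient of $S^3\subset\mathbb C^2$ by $(z,w)\mapsto(\zeta z,\zeta^\beta w)$. We always take $\alpha\geq2$. Its \emph{standard action} rotates the coordinate $w$, and we use the same term for $S^3$.

\subsection{Diffeomorphism groups of the pieces}
We use the following results, together with geometrization.

\begin{theorem}\label{thm:pieces}
\begin{enumerate}
\item $\Diff^+(S^2)\simeq\SO(3)$ \cite{Sma}.
\item If $P$ is a closed 3-manifold of constant curvature $1$, then $\Isom(P)\to\Diff(P)$ is a homotopy equivalence \cite{Hat83,HKMR,BK}.
\item Let $P$ be closed, oriented and irreducible, with infinite fundamental group $\pi$. Then $P$ and the identity component of $\Diff(P)$ are aspherical. Evaluation at a point maps $\pi_1\Diff(P)$ isomorphically onto the centre $Z(\pi)$ \cite{Hat76,Iva,Hat83,Gab,MS,BK}. The groups $\pi/Z(\pi)$ and $\pi_0\Diff(P)$ have finite virtual cohomological dimension. (For the latter see \cite{McC} if $P$ is Haken; otherwise it is finite.)
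\item Let $W$ be a compact connected oriented 3-manifold. Then $B\Diff(W)$ has finite type. If $\partial W\neq\emptyset$, then $B\Diff_\partial(W)$ has the homotopy type of a finite complex \cite{BBS24}.
\end{enumerate}
\end{theorem}

\subsection{Sphere systems}
Let $\Sigma\subset M$ be a finite union of disjoint embedded 2-spheres. The components of $M$ cut along $\Sigma$ are its \emph{pieces}. We call $\Sigma$ a \emph{separating system} if
\begin{itemize}
\item each piece becomes irreducible when its boundary spheres are capped off, and
\item each piece that becomes $S^3$ has at least three boundary spheres.
\end{itemize}
Given the first condition, the second says that the spheres are essential and pairwise non-parallel. Let $\Sep(M)$ be the space of separating systems, with the $C^\infty$ topology. The spaces $\Sep_p(M)$ of chains $\Sigma_0\subsetneq\dots\subsetneq\Sigma_p$ form a semi-simplicial space.

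\begin{theorem}[{\cite{BBS24}}]\label{thm:sep}
The realization $\|\Sep_\bullet(M)\|$ is weakly contractible.
\end{theorem}

The \emph{dual graph} $G$ of a separating system has an edge for each sphere and a vertex $v$ for each piece. The vertex is labelled by the oriented diffeomorphism type $P_v$ of the capped piece, and $H_v$ denotes its set of half-edges. Automorphisms of $G$ act on the half-edges and preserve the labels.

By uniqueness of the prime decomposition, $b_1(G)=g$ and the labels other than $S^3$ are $P_1,\dots,P_n$. If $V_0$ is the number of vertices labelled by $S^3$, the number of edges is therefore
\begin{equation}\label{eq:edges}
E=V_0+n+g-1 .
\end{equation}
Since $2E\geq3V_0$, only finitely many graphs occur. If $\Sigma_0\subsetneq\dots\subsetneq\Sigma_p$ is a chain and $G$ is the dual graph of $\Sigma_p$, then \eqref{eq:edges} gives
\begin{equation}\label{eq:chain}
p\leq V_0,\qquad\text{and}\qquad p\leq V_0-1\ \text{ if } n=0 .
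\end{equation}

\subsection{Circle actions}
We regard a labelled surface $F$ as an orbifold. Let $L$ be a Hermitian orbifold line bundle on $F$ such that, at a cone point labelled $(\alpha,\beta)$, rotation by $2\pi/\alpha$ acts on the fibre by $e^{2\pi i\beta/\alpha}$. It is unique up to isomorphism because $\partial F\neq\emptyset$. Choose a smooth function $\rho$ on $F$ that is positive in the interior and vanishes to first order on $\partial F$. We define
\[
M(F)=\{(x,w):x\in F,\ w\in L_x,\ |w|^2=\rho(x)\},
\]
and let $T_F$ be the circle rotating $w$. Its fixed set is $\partial F$. A disk with at most one cone point gives $S^3$ or a lens space, with the standard action.

\begin{theorem}[Raymond; see \cite{Ray,Orl}]\label{thm:raymond}
A closed connected oriented 3-manifold with a fixed point free circle action is prime. One with an effective circle action that has a fixed point is equivariantly and orientedly diffeomorphic to $M(F)$, for a unique labelled surface $F$. The manifold $M(F)$ is the connected sum of $U_{b_1(F)}$ and the lens spaces given by the labels.
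\end{theorem}

Let $\mathcal D_F$ be the group of label-preserving orbifold diffeomorphisms of $F$, of either orientation.

\begin{lemma}\label{lem:normalizer}
There is an extension
\[
1\to C^\infty(F,S^1)\to N(T_F)\to\mathcal D_F\to1 .
\]
The centralizer $Z(T_F)$ is the preimage of the orientation-preserving subgroup. The same description holds for a piece of $M(F)$ cut along invariant spheres.
\end{lemma}

\begin{proof}
Let $\varphi\in\mathcal D_F$. If $\varphi$ preserves the orientation, then $\varphi^*L\cong L$. If it reverses the orientation, then $\varphi^*\overline L\cong L$, since the generator of each isotropy group and its character are both inverted. So $\varphi$ has a unitary or antiunitary lift $\tilde\varphi$ to $L$, unique up to $C^\infty(F,S^1)$. The lift acts on $M(F)$ by
\[
(x,w)\longmapsto\Bigl(\varphi(x),\ \bigl(\rho(\varphi(x))/\rho(x)\bigr)^{1/2}\,\tilde\varphi(w)\Bigr).
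\]
This map preserves the orientation. It commutes with $T_F$ in the first case and inverts $T_F$ in the second.

Conversely, an element of $Z(T_F)$ is of this form away from the fixed set, as one sees on slices. Near a fixed circle, use coordinates $(t,w)$ with $\rho=|w|^2$. A smooth equivariant map has the form
\[
(t,w)\mapsto\bigl(a(t,|w|^2),\ b(t,|w|^2)\,w\bigr)
\]
with $a$ and $b$ smooth \cite{Sch}, and $b$ has no zeros for a diffeomorphism. Hence the element is of the stated form up to $\partial F$. Finally, $Z(T_F)$ has index at most two in $N(T_F)$.
\end{proof}

Every labelled surface has an orientation-reversing diffeomorphism fixing the cone points. So each action is conjugate to its inverse. As $M$ is not prime, Theorem \ref{thm:raymond} identifies $\F(M)$ with the set of conjugacy classes of circles in $\Diff^+(M)$.

For $F\in\F(M)$, let $F^\circ$ be the complement of the cone points. Then $\chi(F^\circ)=1-g-n<0$, so the components of $\mathcal D_F$ are contractible \cite{Gra}, and $\mathcal D_F\simeq\Gamma_F$. Here orbifold diffeomorphisms and diffeomorphisms of the marked surface give the same homotopy type. Both reduce to those that are isometries near the cone points.

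\section{Thin handles}\label{sec:thin}

Fix a dual graph $G$. We consider three moduli spaces.
\begin{itemize}
\item $\B_G$ is the moduli space of oriented manifolds diffeomorphic to $M$, with a separating system and an identification of its dual graph with $G$.
\item $\widetilde\B_G$ is the moduli space of these data together with a circle of diffeomorphisms preserving the system.
\item $\widehat\B_G$ is the double cover of $\widetilde\B_G$ on which the circle is identified with $S^1$.
\end{itemize}
This section gives a finite dimensional model for the map $\widetilde\B_G\to\B_G$.

\subsection{Cutting and gluing}
Let $\B_v$ be the moduli space of oriented manifolds diffeomorphic to $P_v$ minus open balls, with the boundary spheres indexed by $H_v$. Let $\mathcal S$ be the moduli space of oriented 2-spheres. Let $\widehat\B_v$ and $\widehat{\mathcal S}$ be the moduli spaces of the same objects with an effective action of $S^1$.

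\begin{lemma}\label{lem:cut}
The space $\B_G$ is the homotopy fibre product of
\[
\prod_v\B_v\longrightarrow\prod_{\text{half-edges}}\mathcal S\longleftarrow\prod_{\text{edges}}\mathcal S .
\]
The left map takes the boundary spheres. The right map sends a sphere to itself and its opposite. The same holds with hats on all spaces.
\end{lemma}

\begin{proof}
A bundle with a separating system can be cut along the system. Conversely, bundles of pieces can be glued along orientation-reversing identifications of their boundary spheres, once collars are chosen. The space of collars is contractible, so these constructions are inverse up to homotopy. The identifications compute the homotopy fibre product because restricting diffeomorphisms to the boundary is a fibration, by isotopy extension.

Collars and isotopy extension are obtained from vector fields, which can be averaged over $S^1$. So the same argument applies equivariantly. An effective action on $M$ is effective on each piece. It is also effective on each invariant sphere, because the points with nontrivial stabilizer form a set of dimension at most one.
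\end{proof}

Replacing a point $x$ by the sphere of rays in its tangent space gives an equivalence
\begin{equation}\label{eq:vertex}
\Conf_{H_v}(P_v)\hq\Diff^+(P_v)\xrightarrow{\ \simeq\ }\B_v .
\end{equation}
To see this, fibre the two automorphism groups over the derivatives at the points and over the diffeomorphisms of the boundary, respectively. The bases agree by Theorem \ref{thm:pieces}(1). Both fibres are equivalent to the group of diffeomorphisms that are the identity near the points. Under \eqref{eq:vertex}, the maps to $\mathcal S\simeq B\SO(3)$ classify the tangent spaces at the marked points.

\subsection{Construction: 3-manifolds from framed configurations}\label{sec:construction}
For the rest of this section all $P_i$ are lens spaces. We give each $P_v$ a round metric and put $K=\prod_v\Isom^+(P_v)$. Let $C_G$ be the manifold whose points consist of
\begin{itemize}
\item a configuration $(x_h)_{h\in H_v}$ of distinct points of $P_v$, for each vertex $v$;
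\item an orientation-reversing isometry $T_{x_h}\to T_{x_{h'}}$, for each edge $\{h,h'\}$.
\end{itemize}
It has dimension $3\cdot2E+3E=9E$, and $K$ acts on it.

A point $c\in C_G$ defines a manifold $M_c$. We replace each $x_h$ by the unit sphere of its tangent space. For each edge we then attach a handle $S^2\times[0,1]$ by means of the given isometry. The radial geodesics determine the smooth structure, and the middle spheres of the handles form a separating system with dual graph $G$. This construction is natural for $K$, so it defines a map $C_G\hq K\to\B_G$.

\begin{proposition}\label{prop:thin}
The map $C_G\hq K\to\B_G$ is a weak equivalence.
\end{proposition}

\begin{proof}
By its definition, $C_G\hq K$ is the homotopy fibre product of
\[
\prod_v\Conf_{H_v}(P_v)\hq\Isom^+(P_v)\longrightarrow\prod_{\text{half-edges}}B\SO(3)\longleftarrow\prod_{\text{edges}}B\SO(3).
\]
This diagram maps to that of Lemma \ref{lem:cut}. The map is an equivalence on each term, by \eqref{eq:vertex} and Theorem \ref{thm:pieces}(1),(2).
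\end{proof}

This is a form of the description of the moduli space by configuration spaces given in \cite{BBS26}. We need to know that it is compatible with circle actions.

\subsection{The equivariant construction}
Let $\widetilde C_G$ be the space of pairs $(c,T)$, where $c\in C_G$ and $T$ is a circle in the stabilizer $K_c$. Thus
\[
\widetilde C_G=\coprod_{[T]}K\times_{N_K(T)}C_G^T ,
\]
the union being over conjugacy classes of circles in $K$.

An isometry of a connected manifold is determined by its derivative at one point. Since $G$ is connected, $K_c$ therefore acts faithfully on each $T_{x_h}$. In particular $T$ acts effectively on $M_c$, and it preserves the separating system. We obtain a homotopy commutative square
\begin{equation}\label{eq:square}
\begin{array}{ccc}
\widetilde C_G\hq K&\longrightarrow&\widetilde\B_G\\
\downarrow&&\downarrow\\
C_G\hq K&\longrightarrow&\B_G ,
\end{array}
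\end{equation}
since both composites classify the same bundle. Here we use that a smooth family of actions of a compact group on a compact manifold is locally trivial \cite{PS}.

\begin{lemma}\label{lem:linear}
An effective isometric action of $S^1$ with a fixed point, on an oriented spherical space form, is isometric to a standard action. Its centralizer among the orientation-preserving isometries is a 2-torus. This torus acts transitively on the fixed circle, with stabilizer the given $S^1$.
\end{lemma}

\begin{proof}
Lift the action to $S^3$ so that it has a fixed point. In suitable oriented coordinates it is $(z,w)\mapsto(z,e^{i\theta}w)$. The centralizer of this action in $\SO(4)$ is the diagonal torus.

The deck group commutes with the lifted action, because $S^1$ is connected. So it is a subgroup of the diagonal torus acting freely, and is generated by some $(\zeta,\zeta^\beta)$. For the same reason, the centralizer downstairs is the quotient of the diagonal torus by the deck group. The last statement follows.
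\end{proof}

\begin{proposition}\label{prop:equivariant}
The map $\widetilde C_G\hq K\to\widetilde\B_G$ is a weak equivalence.
\end{proposition}

\begin{proof}
We may pass to the double covers on which the circle is identified with $S^1$. Both sides are then homotopy fibre products of vertex and edge terms, by Lemma \ref{lem:cut} and by the definition of $C_G$. We compare these terms.

\emph{Edges.} An effective action on an oriented 2-sphere is conjugate to a rotation. Its group of equivariant orientation-preserving diffeomorphisms is an extension of $\Diff^+([0,1])$ by $C^\infty([0,1],S^1)$. So $\widehat{\mathcal S}\simeq BS^1$. The moduli space of oriented Euclidean 3-spaces with an effective isometric action is also $BS^1$. In both cases $S^1$ is the acting circle, so the comparison map is an equivalence.

\emph{Vertices.} Consider a point of $\widehat\B_v$. Capping it off gives an action on $P_v$ with fixed points. By Theorem \ref{thm:raymond} its orbit space is a disk, with one cone point if $P_v$ is a lens space and none if $P_v=S^3$. The orbit space of the piece itself is therefore a polygon. Its sides are alternately the images of the boundary spheres and arcs of fixed points.

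The components of $\widehat\B_v$ are thus indexed by a cyclic order on $H_v$ and, if $P_v\neq S^3$, a label $(\alpha,\beta)$ with $L(\alpha,\beta)\cong P_v$. The orientation-preserving diffeomorphisms of the polygon that preserve each side and the cone point form a contractible group. By Lemma \ref{lem:normalizer}, each component of $\widehat\B_v$ is $BS^1$ for the acting circle.

On the other side, lens spaces that are orientedly diffeomorphic are orientedly isometric. Together with Lemma \ref{lem:linear}, this shows that the isometric actions on $P_v$ with a fixed point are classified by the same labels. For each of them, the vertex term is the homotopy quotient of the configuration space of $H_v$ on the fixed circle by the centralizing torus. Configurations on a circle modulo rotation form one open simplex for each cyclic order. So this term also has one component $BS^1$ for each cyclic order, again for the acting circle. The comparison map is therefore an equivalence.
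\end{proof}

\section{Circle actions and moduli spaces of surfaces}\label{sec:surfaces}

Fix $F\in\F(M)$ and an identification $M\cong M(F)$. Write $T=T_F$.

\subsection{Invariant sphere systems}

\begin{proposition}\label{prop:arcs}
The realization $\|\Sep_\bullet(M)^T\|$ is weakly contractible. The group $\Gamma_F$ has finite dimensional cohomology with coefficients in any finite dimensional rational representation, and it vanishes above degree $2g+n-2$.
\end{proposition}

\begin{proof}
Each sphere of an invariant system is invariant, and $T$ acts on it effectively, hence by rotation. At the two poles its tangent plane is invariant, so the sphere is transverse to the fixed set. Its image in $F$ is therefore an arc that avoids the cone points and meets $\partial F$ transversely in its endpoints. Conversely, the preimage of such an arc is an invariant sphere.

A region $F'$ of the complement of a system of arcs gives the capped piece $M(F')$. By Theorem \ref{thm:raymond} this is irreducible exactly when $F'$ is a disk with at most one cone point. So $\Sep(M)^T$ is the space of arc systems that cut $F$ into such disks, with at least three arc sides on each disk that has no cone point. These are the \emph{filling} systems of essential, pairwise non-parallel arcs.

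The identity component of $\mathcal D_F$ is contractible, and acts transitively on each component of this space. An element of it that preserves a filling system preserves each arc with its orientation. Cutting into disks shows that these elements form a contractible group. Hence the components of $\Sep(M)^T$ are contractible, and so are those of each $\Sep_p(M)^T$.

It follows that $\|\Sep_\bullet(M)^T\|$ is equivalent to the nerve of the poset of isotopy classes of filling systems. Collapse each boundary circle of $F$ to a marked point, and regard the cone points as punctures at which no arc ends. The nerve is then Harer's spine, which is contractible \cite[\S\S1--2]{Har}.

The group $\Gamma_F$ acts on the spine with finite stabilizers and finitely many orbits of simplices. From \eqref{eq:edges} and $2E\geq3V_0+n$ we get $V_0\leq2g+n-2$. By \eqref{eq:chain} this bounds the dimension of the spine.
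\end{proof}

\subsection{The cohomology of the normalizer}

\begin{proposition}\label{prop:normalizer}
There is an isomorphism
\[
H^k(BN(T))\cong\bigoplus_{i+j+2m=k}H^i\bigl(\Gamma_F;\Lambda^jH_1(F)\otimes\varepsilon^{j+m}\bigr).
\]
The ring $H^*(BN(T))$ is a finitely generated free module over a polynomial ring on one class of degree $4$. Its quotient by the nilpotent elements is this polynomial ring.
\end{proposition}

\begin{proof}
Put $A=C^\infty(F,S^1)\simeq S^1\times H^1(F;\Z)$. Then
\[
H^*(BA)=\Q[u]\otimes\Lambda^*H_1(F),\qquad|u|=2,
\]
where $H_1(F)$ lies in degree one and $u$ is given by evaluation at a point of $F$. An element $\varphi\in\mathcal D_F$ acts on $A$ by $f\mapsto(f\circ\varphi^{-1})^{\varepsilon(\varphi)}$. The summand $u^m\Lambda^jH_1(F)$ is therefore the representation $\Lambda^jH_1(F)\otimes\varepsilon^{j+m}$ of $\Gamma_F$.

By Lemma \ref{lem:normalizer}, the formula will follow if the Serre spectral sequence of $BN(T)\to B\Gamma_F$ degenerates. It is the invariant part of the spectral sequence of the double cover $BZ(T)\to B\Gamma_F^+$, where $\Gamma_F^+=\ker\varepsilon$. We work with the latter.

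First we show that $u$ survives. The space $BZ(T)$ carries a bundle with fibre $F^\circ$, and $L$ defines a line bundle on its total space. The Becker--Gottlieb transfer \cite{BG} of the first Chern class is a class in $H^2(BZ(T))$. Over $BA$ the surface bundle is trivial, so this class restricts to $\chi(F^\circ)u$. Since $\chi(F^\circ)\neq0$, we obtain a class $\tilde u$ extending $u$. It changes sign under the deck transformation.

Next we use Lieberman's trick. Choose an integer $r>1$ that is congruent to $1$ modulo the order of every cone point. Then $L^{\otimes r}\cong L$. Taking $r$-th tensor powers defines an endomorphism of $Z(T)$, which covers the identity of $\Gamma_F^+$ and restricts to $f\mapsto f^r$ on $A$. It acts on the part of $E_2$ with coefficients in $u^m\Lambda^jH_1(F)$ by $r^{m+j}$.

In fibre degree less than $j$, all its eigenvalues are less than $r^j$. So every differential vanishes on $H^*(\Gamma_F^+;\Lambda^jH_1(F))$. These classes and $u$ generate $E_2$, and the spectral sequence degenerates.

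It follows from Proposition \ref{prop:arcs} that $H^*(BZ(T))$ is a finitely generated free $\Q[\tilde u]$-module. The classes with $i>0$ or $j>0$ are nilpotent, and the quotient by them is $\Q[\tilde u]$. Taking invariants gives the last two statements, for the polynomial ring $\Q[\tilde u^2]$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

\subsection{Reduction to a single graph}
Put
\[
X_p=\Sep_p(M)\hq\Diff^+(M),\qquad\widetilde X_p=\coprod_{F\in\F(M)}\Sep_p(M)^{T_F}\hq N(T_F).
\]
By Theorem \ref{thm:sep} and Proposition \ref{prop:arcs}, the realization of $\widetilde X_\bullet\to X_\bullet$ is equivalent to the map
\[
\widetilde X:=\coprod_{F\in\F(M)}BN(T_F)\longrightarrow X:=B\Diff^+(M).
\]
Filtering by skeleta gives a spectral sequence
\begin{equation}\label{eq:ss}
E_1^{p,q}=H^q(X_p,\widetilde X_p)\ \Longrightarrow\ H^{p+q}(X,\widetilde X).
\end{equation}

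A chain of separating systems consists of its largest member and a chain of sets of edges in the dual graph $G$ of that member. Whether a set of edges defines a separating system depends only on $G$. Also, every subsystem of an invariant system is invariant. If $\mathrm{Ch}_p(G)$ is the finite set of possible chains, we therefore have
\begin{equation}\label{eq:E1}
E_1^{p,q}=\bigoplus_G\Bigl(H^q(\B_G,\widetilde\B_G)\otimes\Q^{\mathrm{Ch}_p(G)}\Bigr)^{\mathrm{Aut}(G)} .
\end{equation}
The sum is finite, and $\mathrm{Ch}_p(G)$ is empty unless $p$ satisfies \eqref{eq:chain}.

\subsection{Localization for a single graph}

\begin{proposition}\label{prop:local}
If all $P_i$ are lens spaces, then $H^q(\B_G,\widetilde\B_G)=0$ for $q>9g+7n-9-V_0$.
\end{proposition}

\begin{proof}
By Propositions \ref{prop:thin} and \ref{prop:equivariant}, we may replace the right column of \eqref{eq:square} by the left one. Each stabilizer $K_c$ is a closed subgroup of $\SO(3)$. Its identity component is trivial, a circle, or $\SO(3)$.

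Suppose that the last case occurs. Then $\SO(3)$ acts on each $P_v$, fixing the marked points. Its lift to $S^3$ is the standard action, which the deck group must centralize. So $P_v$ is $S^3$ or $\RP^3$, with two fixed points or one, respectively. Vertices labelled by $S^3$ have valence at least three. Hence $G$ is a single edge and $M=\RP^3\#\RP^3$.

In that case $C_G=K/\SO(3)$ and $\widetilde C_G=K/\mathrm O(2)$. The map $B\mathrm O(2)\to B\SO(3)$ is an isomorphism on rational cohomology, so the relative cohomology vanishes entirely.

In all other cases each $K_c$ contains at most one circle. The map $\widetilde C_G\to C_G$ is then the inclusion of the closed invariant submanifold of points with infinite stabilizer.

Before counting dimensions we shrink $C_G$. Regard $S^3$ as the boundary of hyperbolic space $\mathbb H^4$. For at least three distinct points of $S^3$, the sum of their Busemann functions is proper and strictly convex. Its minimum is the conformal barycentre \cite{DE}. This defines a smooth $\SO^+(4,1)$-equivariant map from the configuration space to $\mathbb H^4$, and equivariance makes it a submersion.

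Let $C_G^0\subset C_G$ be the submanifold on which the barycentre at each vertex labelled by $S^3$ is the origin. It has codimension $4V_0$. Move each barycentre to the origin by the hyperbolic translations along the geodesic joining them. Transport the isometries of the edges by the derivatives of these conformal maps, rescaled to be isometries. This is a $K$-equivariant deformation retraction of $C_G$ onto $C_G^0$. Being equivariant, it preserves $\widetilde C_G$.

Now give the pair $(C_G^0,\,C_G^0\cap\widetilde C_G)$ an equivariant cell structure \cite{Ill}. Each relative cell is $K/H\times D^d$ with $H$ finite, so that $d\leq\dim C_G^0-\dim K$. Its homotopy quotient is $BH\times D^d$, which contributes to the relative rational cohomology only in degree $d$.

The isometry group of a lens space contains a 2-torus, so $\dim K\geq6V_0+2n$. Using \eqref{eq:edges},
\[
d\leq(9E-4V_0)-(6V_0+2n)=9g+7n-9-V_0 .\qedhere
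\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(2)]
By Proposition \ref{prop:local} and \eqref{eq:chain}, the summand of $G$ in \eqref{eq:E1} vanishes for $p+q>D$. Hence $H^k(X,\widetilde X)=0$ for $k>D$, by \eqref{eq:ss}. The long exact sequence shows that $H^k(X)\to H^k(\widetilde X)$ is an isomorphism for $k>D$. The formula for the target is Proposition \ref{prop:normalizer}.
\end{proof}

\subsection{The case of a summand that is not a lens space}

\begin{proof}[Proof of Theorem \ref{thm:main}(1)]
Let $P=P_i$ be such a summand. Then $\F(M)$ is empty by Theorem \ref{thm:raymond}. In view of \eqref{eq:ss} and \eqref{eq:E1}, it suffices to show that each $H^*(\B_G)$ is finite dimensional.

Choose a half-edge $h$ at the vertex labelled by $P$. By Lemma \ref{lem:cut} and \eqref{eq:vertex}, there is a map
\[
\B_G\to Y:=P\hq\Diff^+(P)
\]
recording $P$ and the point $x_h$. Let $\wp\in H^4(\B_G)$ be the Pontryagin class of the tangent space at $x_h$. It is pulled back from $Y$.

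We claim that the cohomology of $Y$ vanishes in high degrees. If $\pi=\pi_1P$ is finite, then $Y\simeq P\hq\Isom^+(P)$. The stabilizers are finite by Lemma \ref{lem:linear}, and the claim follows. If $\pi$ is infinite, Theorem \ref{thm:pieces}(3) shows that $Y$ is aspherical, and that $\pi_1Y$ is an extension of $\pi_0\Diff^+(P)$ by $\pi/Z(\pi)$. Both groups have finite rational cohomological dimension, so the claim follows again. Thus $\wp$ is nilpotent.

Let $\B'_G\to\B_G$ be the $\SO(3)$-bundle of oriented frames at $x_h$. By Lemma \ref{lem:cut} and \eqref{eq:vertex}, we can build $\B'_G$ as a tower of fibrations, following a spanning tree of $G$. We start with $P$ and its framed point, whose moduli space is $B\Diff_\partial(P\setminus\mathring D^3)$. Each further step is of one of three kinds.
\begin{itemize}
\item We add a marked point on a vertex $v$ that is already present. The fibre is $P_v$ minus finitely many points.
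\item We attach a new vertex $v$ along an edge of the tree. The fibre is $B\Diff_\partial(P_v\setminus\mathring D^3)$.
\item We glue an edge outside the tree. The fibre is $\SO(3)$.
\end{itemize}
By Theorem \ref{thm:pieces}(4), all these spaces have the homotopy type of finite complexes. Hence so does $\B'_G$.

The Gysin sequence embeds $H^*(\B_G)/(\wp)$ in $H^*(\B'_G)$. So $H^*(\B_G)$ is a finitely generated $\Q[\wp]$-module. Since $\wp$ is nilpotent, it is finite dimensional.
\end{proof}

\subsection{Proof of Corollary \ref{cor:main}}
By Theorem \ref{thm:raymond}, $M$ has an effective circle action exactly when all $P_i$ are lens spaces. In that case $R$ is infinite dimensional, by Theorem \ref{thm:main}(2) and Proposition \ref{prop:normalizer}. Together with Theorem \ref{thm:main}(1), this proves (1).

For (2), put $S=\prod_FH^*(BN(T_F))$. It is a finitely generated free module over $\Q[w]$, where $w$ has the component $\tilde u^2$ in each factor. This gives the periodicity.

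A large power of $w$ is the image of some $x\in R$. The image of $R$ in $S$ is a submodule of a finitely generated $\Q[x]$-module. The kernel is finite dimensional, since $X$ has finite type. So $R$ is a finitely generated $\Q[x]$-module, and $x$ is not nilpotent. Hence $R$ is a finitely generated algebra of Krull dimension one.

The kernel of $R\to S$ is nilpotent. So $R$ modulo its nilpotent elements is a subring of $\prod_F\Q[\tilde u^2]$ that contains all elements of high degree. Its minimal primes are the kernels of the projections to the factors, and these are distinct.

For (3), keep only the terms with $j=0$ in Theorem \ref{thm:main}. In four consecutive degrees from $9g-9$ on, each of $H^i(\Gamma_F;\Q)$ and $H^i(\Gamma_F;\varepsilon)$ occurs exactly once. Their sum is $H^i(\Gamma_F^+)$.

Let $F$ have genus $h\geq2$ and $b$ boundary circles. Then $B\Gamma_F^+$ fibres over the classifying space of the mapping class group of the closed surface of genus $h$. The fibre is the space of unordered configurations of $b$ points on that surface. Its Euler characteristic is $\binom{2-2h}{b}\neq0$, so the transfer shows that $H^*(\M_h)$ injects into $H^*(\Gamma_F^+)$. This proves the inequality. The total Betti number of $\M_h$ grows faster than exponentially, by Harer and Zagier \cite{HZ}.\qed

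\subsection{An example computation}
Write $F_{h,b}$ for the surface of genus $h$ with $b$ boundary circles.

Take first $M=U_2$. For $F_{0,3}$ the group $\Gamma_F^+=S_3$ has no invariants in $\Lambda^jH_1(F)$ for $j>0$. So only the terms with $i=j=0$ and $m$ even occur. For $F_{1,1}$ we have $\Gamma_F=\mathrm{GL}_2(\Z)$ and $\Lambda^2H_1(F)=\varepsilon$. The terms that occur have $i=0$, and either $j=0$ with $m$ even or $j=2$ with $m$ odd. Thus, for $k\geq9$, we have $b_k=3$ if $4\mid k$ and $b_k=0$ otherwise. This is the manifold treated in all degrees in \cite{BBS26}.

Now take $M=U_3$. The pure mapping class group of $F_{0,4}$ acts trivially on $H_1(F)$. As representations of $S_4$, its cohomology groups are the trivial one in degree $0$ and the two-dimensional irreducible one in degree $1$. Neither occurs in $\Lambda^jH_1(F)$ for $j>0$. So $F_{0,4}$ contributes one class in each degree divisible by $4$.

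For $F_{1,2}$, the hyperelliptic involution is central and acts by $-1$ on $H_1(F)$. So only $j=0$ and $j=2$ occur, and we may compute with the pure mapping class group. This is an extension of $\mathrm{SL}_2(\Z)$ by the fundamental group of the punctured torus. Let $H$ be the first homology of the closed torus.
\begin{itemize}
\item With trivial coefficients, the cohomology is $\Q$ in degree $0$. This gives one class in each degree divisible by $4$.
\item With coefficients in $H$, the cohomology has one class in degree $1$ and one in degree $2$. The latter is the Eisenstein class in $H^1(\mathrm{SL}_2(\Z);\mathrm{Sym}^2H)$.
\end{itemize}
The module $\Lambda^2H_1(F)$ is a non-split extension of $\Q$ by $H\otimes\varepsilon$. Its cohomology is therefore spanned by the Eisenstein class. The fibre also has first cohomology $H\otimes\varepsilon$, so the two twists cancel, and orientation reversal acts on this class by $-1$. It contributes in the degrees $4+2m$ with $m$ odd. Altogether, for $k\geq18$,
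\[
\dim H^k(B\Diff^+(U_3);\Q)=
\begin{cases}
2&k\equiv0\pmod4,\\
1&k\equiv2\pmod4,\\
0&k\text{ odd}.
\end{cases}
\]

\section{An operadic interpretation -- informal remarks}

Nothing in this section is used above. The framed configuration spaces of $S^3$ modulo $\SO(4)$ form the cyclic framed little 3-disks operad \cite{Bud}. One can think of $B\Diff^+(U_g)$ as the genus $g$ part of its derived modular envelope, just as the framed little 2-disks operad gives handlebodies \cite{Gia}.

The configurations fixed by a circle lie on a great circle. They form the cyclic associative operad, whose derived modular envelope consists of ribbon graphs. In these terms, Theorem \ref{thm:main} says that localization from $S^3$ to $S^1$ commutes with gluing handles, up to an error in a bounded range of degrees.

The error comes from the configurations with finite stabilizer. Computing it would determine the cohomology in the degrees $k\leq D$ as well. A natural approach is to find a small rational model of the cyclic framed little 3-disks operad, to play the part of the Batalin--Vilkovisky cooperad in \cite{CIW}. We leave this open.

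\end{document}
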